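\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\bbT}{{\mathbb{T}}}
\newcommand{\bbE}{{\mathbb{E}}}
\newcommand{\bbP}{{\mathbb{P}}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\sD}{{\mathsf D}}
\newcommand{\sK}{{\mathsf K}}
\newcommand{\sM}{{\mathsf M}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
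\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title{Thouless Widths and Dynamical Localization for Random Schr\"odinger
Operators in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
We prove a Thouless criterion for the Anderson model on $\bbZ^d$: localization
is equivalent to the insensitivity of finite volume eigenvalues to a change from
periodic to antiperiodic boundary conditions. When the single-site distribution
is smoothed by a Cauchy law, we show that the threshold for the ratio of
Thouless width to eigenvalue spacing is a constant, independent of the size of
the sample, as predicted by the scaling theory of localization.
\end{abstract}

\section{Introduction}

Let $H=\Delta+V$ be the Anderson Hamiltonian on $\ell^2(\bbZ^d)$, $d\ge1$:
\begin{equation}
(H\psi)(x)=\sum_{y\sim x}\psi(y)+V_x\psi(x),
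\end{equation}
where the $V_x$ are independent and identically distributed. We consider two
classes of distributions.
\begin{enumerate}
\item[(A)] $V_x$ has a bounded density of compact support.
\item[(B)] $V_x=W_x+\lambda\omega_x$. Here $\lambda>0$, the $W_x$ are bounded
i.i.d.\ variables with an arbitrary law, and the $\omega_x$ are independent of
each other and of $W$, with density $\frac1{\pi(1+t^2)}$.
\end{enumerate}
Thus (B) is any bounded Anderson model with an arbitrarily weak Cauchy noise
added. For $W=0$ it is the Lloyd model \cite{Ll}. Writing $|x|=\max_j|x_j|$, we
measure the spreading of a wave packet by
\[
P_\psi(r,T)=\frac2T\int_0^\infty e^{-2t/T}\sum_{|x|>r}
\left|\ip{\delta_x}{e^{-itH}\psi}\right|^2dt .
\]

The subject of this paper is whether spreading can be decided by looking at the
eigenvalues of one finite sample. Edwards and Thouless \cite{ET,T} proposed that
it can. One changes the boundary conditions from periodic to antiperiodic, and
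divides the resulting shift of the eigenvalues (the Thouless width) by their
spacing. The system should be an insulator if this ratio is small. The scaling
theory of Abrahams, Anderson, Licciardello and Ramakrishnan \cite{AALR} is built
on a strong form of this idea. It identifies the ratio with a dimensionless
conductance and postulates a threshold which \emph{does not depend on the size of
the sample}. A conductance which is below the threshold at one scale should decay
exponentially at larger scales.

In one dimension there are rigorous results of this kind. Breuer, Last and
Strauss \cite{BLS}, whose work is our starting point, bound $P_\psi(r,T)$ in
terms of Thouless widths and eigenvalue spacings for every bounded potential.
Bruneau, Jak\v si\'c, Last and Pillet \cite{BJLP1,BJLP2} relate Thouless widths to
the Landauer conductance and to absolutely continuous spectrum. These works rely
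on $2\times2$ transfer matrices. In particular, the widths are controlled by a
single polynomial, the discriminant, which also controls the Green's function.

For $d\ge2$ we know of no theorem deducing localization from Thouless widths.
The available finite volume criteria, those of multiscale analysis \cite{FS,GK1}
and of the fractional moment method \cite{AM,ASFH}, are conditions on Green's
functions. Moreover, they ask for smallness by a negative power of the size of
the sample, which pays for the area of its boundary and for resonances. They
therefore leave room for a regime in which the conductance tends to zero slowly
and yet there is no exponential localization. Our aim is to prove the criterion
in every dimension and, for class (B), to exclude such a regime.

We need two definitions. Let $G(x,y;z)=\ip{\delta_x}{(H-z)^{-1}\delta_y}$.

\begin{definition}
The \emph{localization set}, $\calL$, consists of those $E\in\bbR$ for which there
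are $s\in(0,1)$ and $C,\gamma,\delta>0$ such that
\begin{equation}\label{fm}
\bbE|G(0,x;z)|^s\le Ce^{-\gamma|x|}
\end{equation}
for all $x\in\bbZ^d$ and all $z$ with $\Im z>0$ and $|z-E|<\delta$.
\end{definition}

This is the usual region of exponential localization; see
Corollary~\ref{cor-dyn}. For $q\ge2$, our sample is the slab
\[
\Sigma_q=\{0,1,\dots,q\}\times(\bbZ/5q\bbZ)^{d-1},
\]
carrying the i.i.d.\ potential. Extend the potential to
$\bbZ\times(\bbZ/5q\bbZ)^{d-1}$ by reflections in the two faces, so that it has
period $2q$ in $x_1$. Let $H^q(k)$ be the restriction of $\Delta+V$ to one period,
with the boundary condition $\psi(x+2qe_1)=e^{ik}\psi(x)$, and let
$E_{q,1}(k)\le E_{q,2}(k)\le\cdots$ be its eigenvalues. The Thouless widths are
\[
b_{q,j}=|E_{q,j}(\pi)-E_{q,j}(0)| .
\]

\begin{definition}
The \emph{Thouless number} at scale $q$ and energy $E$ is
\[
\tau_q(E)=\bbE\,\#\{j\mid E\text{ lies between }E_{q,j}(0)\text{ and }
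E_{q,j}(\pi)\}.
\]
\end{definition}

Note that $\int\tau_q(E)\,dE=\bbE\sum_jb_{q,j}$. Locally in energy, $\tau_q$ is
the mean width multiplied by the number of eigenvalues per unit energy, that is,
the mean width divided by the mean spacing. Our first theorem says that small
widths force localization.

\begin{theorem}\label{th-power}
Assume {\rm(A)}, and let $I$ be a bounded open interval with center $E_0$. There
is a $q_0$, depending only on $d$, $I$ and the distribution of $V_0$, such that if
\[
\int_I\tau_q(E)\,dE\le q^{-3000d}
\]
for a single $q\ge q_0$, then $E_0\in\calL$.
\end{theorem}

The converse is easier.

\begin{proposition}\label{prop-converse}
Assume {\rm(A)} or {\rm(B)}, and let $E_0\in\calL$. There are $C,c>0$ such that
$\tau_q(E)\le Ce^{-cq}$ for all $q\ge2$ and all $E$ in a neighborhood of $E_0$.
\end{proposition}

\begin{corollary}\label{cor-char}
Assume {\rm(A)}. Then $E_0\in\calL$ if and only if, for some open interval $I$
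centered at $E_0$, $\liminf_{q\to\infty}q^{3000d}\int_I\tau_q(E)\,dE=0$.
\end{corollary}

We have not tried to optimize the exponent. The real question is whether a power
of $q$ is needed at all, and our main result is that for class (B) it is not.

\begin{theorem}\label{th-main}
Assume {\rm(B)}, with $|W_x|\le R$. There is a constant $\tau_c>0$, depending only
on $d$, $\lambda$ and $R$, such that if $|E|\le R$ and
\[
\tau_q(E)<\tau_c\qquad\text{for a single }q\ge2,
\]
then $E\in\calL$. Moreover, \eqref{fm} then holds with $s=1/2$ and
$\gamma^{-1}\le\kappa\,q(\log q)^5$, where $\kappa$ depends only on $d$, $\lambda$
and $R$.
\end{theorem}

The same is true of the Landauer conductance. Let $X$ and $Y$ be the faces $x_1=0$
and $x_1=q$ of $\Sigma_q$. Attach a wide-band lead to each of their sites, by
replacing $\lambda\omega_x$ there with $-i\lambda$. If $G^{X\cup Y}$ is the Green's
function of the resulting operator on $\Sigma_q$, the conductance is
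\[
g_q(E)=4\lambda^2\sum_{x\in X,\,y\in Y}|G^{X\cup Y}(x,y;E)|^2 .
\]

\begin{corollary}\label{cor-dich}
Assume {\rm(B)}, with $|W_x|\le R$. There is a $g_c=g_c(d,\lambda,R)>0$ such that
for each $|E|\le R$ exactly one of the following holds:
\begin{enumerate}
\item $E\in\calL$, and $\tau_q(E)$ and $\bbE\min(1,g_q(E))$ decay exponentially
in $q$.
\item $E\notin\calL$, and $\tau_q(E)\ge\tau_c$ and $\bbE\min(1,g_q(E))\ge g_c$ for
every $q\ge2$.
\end{enumerate}
\end{corollary}

In simple terms, a conductance cannot tend to zero slowly. At every energy outside
$\calL$, including any mobility edge, there is a minimal conductance which is
valid at all scales.

By standard arguments, these criteria give dynamical upper bounds.

\begin{corollary}\label{cor-dyn}
Let $J$ be a compact interval, each point of which satisfies the criterion of
Corollary~\ref{cor-char} in case {\rm(A)}, or that of Theorem~\ref{th-main} in case
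{\rm(B)}. Then there are $C,c>0$ such that, with $\psi=\chi_J(H)\delta_0$,
\[
\bbE\sup_t\left|\ip{\delta_x}{e^{-itH}\psi}\right|\le Ce^{-c|x|},
\qquad \bbE\sup_TP_\psi(r,T)\le Ce^{-cr},
\]
and the spectrum of $H$ in $J$ is almost surely pure point.
\end{corollary}

\begin{remark*}
Our sample differs from the cube of \cite{ET} in two ways. It is doubled by a
reflection, so that a wave leaving through a face finds a matching entrance. It is
also wider than it is thick, so that a wave escaping from a small cube must cross
a copy of it. We do not prove the criterion for the undoubled cube, nor the
constant threshold for class (A). Our threshold also depends on $\lambda$ and $R$,
whereas \cite{AALR} expects a universal one.
\end{remark*}

\begin{remark*}
We do not prove that $\calL\ne\bbR$ for any model. This is expected for $d\ge3$ and
weak disorder. For the uniform distribution, absolutely continuous spectrum in
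that regime is announced in \cite{OAI}. Granting this, Theorem~\ref{th-power} gives
a polynomial lower bound on the Thouless widths there. We make no use of
\cite{OAI}.
\end{remark*}

Let us describe the proof of Theorem~\ref{th-main}. Lloyd \cite{Ll} observed that
averaging an analytic function over a Cauchy variable amounts to evaluating it at
an imaginary point. We read this as saying that every site of the sample is a
potential lead. If $T_n$ are the transmission eigenvalues between two sets, then
$1-\prod_n(1-T_n)$ turns out to be a conditional variance of a scattering
determinant. Its expectation is therefore monotone and subadditive in the two
sets, like a crossing probability in percolation, and we show that it is dominated
by the Thouless number. Barriers in series obey a product inequality whose
constant does not depend on their area. A renormalization argument modeled on
Kesten's finite size criterion for percolation \cite{K} then applies. The product
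inequality rests on a weak-$L^1$ bound for Hilbert--Schmidt norms, of the kind
brought into localization theory in \cite{AENSS}; we give a short proof of the
version we need.

The paper is organized as follows. Section~2 expresses the Thouless number through
a Schur complement and proves Theorem~\ref{th-power}. Section~3 proves
Theorem~\ref{th-main}. Section~4 contains the proofs of the corollaries and of
Proposition~\ref{prop-converse}. Section~5 applies the constant threshold to
energies outside $\calL$. There we show that transport is at least as fast as
$T^{1/d}$, which is the rate dictated by the eigenvalue spacing.

\section{Preliminary Estimates and Proof of Theorem \ref{th-power}}

For a graph $\Lambda$ carrying a potential, $H_\Lambda$ is the sum of its adjacency
matrix and the potential, and $G_\Lambda=(H_\Lambda-z)^{-1}$. Subsets are given the
induced graph structure. We write $\Pi_A$ for the projection onto $\ell^2(A)$,
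$M_{AB}=\Pi_AM\Pi_B$, and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. We let
$Q_r=\{|x|\le r\}$ and $\partial_r=\{|x|=r\}$, both in $\bbZ^d$ and in discrete
tori. All Green's functions below are symmetric matrices. For
$x\in\Omega\subset\Lambda$ we have the geometric resolvent identity
\begin{equation}\label{gre}
G_\Lambda(x,y)=G_\Omega(x,y)-\sum_{v\in\Omega,\ v'\in\Lambda\setminus\Omega,\ v\sim v'}
G_\Omega(x,v)G_\Lambda(v',y),
\end{equation}
where $G_\Omega(x,y)=0$ if $y\notin\Omega$.

We use four known facts. The first three hold under both (A) and (B), and may be
found in \cite{AW}.
\begin{enumerate}
\item (A priori bound \cite{AM}.) For $0<s<1$,
$\bbE|G_\Lambda(x,y;z)|^s\le C_s$, uniformly in $\Lambda$, $x$, $y$ and $z$. Real $z$
is allowed if $\Lambda$ is finite.
\item (Wegner estimate.) If $K$ is a fixed real symmetric $n\times n$ matrix and $V$
is diagonal with independent entries distributed as $V_0$, then
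$\bbP(\|(K+V)^{-1}\|\ge t)\le Cn/t$, with $C$ independent of $K$ and $n$.
\item (Combes--Thomas estimate.) For nearest neighbor hopping bounded by $2$ and
$|\Im z|\ge\eta_0>0$, $|G_\Lambda(x,y;z)|\le Ce^{-c\,\mathrm{dist}(x,y)}$, where $C$
and $c$ depend only on $d$ and $\eta_0$.
\item (Finite volume criterion \cite[Theorem 1.2]{ASFH}.) Under (A) there is a
$c_*>0$ such that, if
\begin{equation}\label{asfh}
r^{3(d-1)}\max_{u\in\partial_r}\bbE|G_{Q_r}(0,u;z)|^{1/8}\le c_*
\end{equation}
for some $r\ge1$ and some nonreal $z$, then \eqref{fm} holds at $z$ with $s=1/8$.
The constants in \eqref{fm} depend only on $r$, $d$ and the distribution.
\end{enumerate}

Let $H^\circ$ be the operator on the interior $\Sigma_q\setminus(X\cup Y)$ of the
slab, and let $G^\circ_{m,n}$ be the block of $G^\circ=(H^\circ-z)^{-1}$ between the
layers $x_1=m$ and $x_1=n$. Identifying each layer with the cross section, define
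\[
\sA=H_X-z-2G^\circ_{1,1},\qquad \sD=H_Y-z-2G^\circ_{q-1,q-1},\qquad
\sB=-2G^\circ_{1,q-1},
\]
\[
\sM=\begin{pmatrix}\sA&\sB\\ \sB^t&\sD\end{pmatrix}.
\]
Let $\widehat H$ be $H_{\Sigma_q}$ with the bonds between the faces and the interior
multiplied by $\sqrt2$. Then $\sM$ is the Schur complement of $\widehat H-z$ on
$X\cup Y$. Write $\nu(M)$ for the number of negative eigenvalues of a self-adjoint
matrix $M$, and set
\[
\xi(E)=\nu(H^q(0)-E)-\nu(H^q(\pi)-E).
\]
Since the eigenvalues are listed in increasing order, $\tau_q(E)=\bbE|\xi(E)|$. We
begin with

\begin{lemma}\label{lem-index}
For each $z=E\in\bbR$, almost surely,
\begin{gather}
\xi(E)=\nu(\sM)-\nu(\sA)-\nu(\sD),\label{index}\\
\nu(\widehat H-E)=\xi(E)+\nu(H^\circ-E)+\nu(\sA)+\nu(\sD).\label{index2}
\end{gather}
\end{lemma}

\begin{proof}
Almost surely $H^\circ-E$ is invertible. Deleting the layers $X$ and $Y$ from one
period leaves two mirror copies of the interior. In the Schur complement of
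$H^q(k)-E$ on $X\cup Y$, each copy contributes $-G^\circ_{1,1}$ and
$-G^\circ_{q-1,q-1}$ to the diagonal blocks. Their contributions to the
off-diagonal block add up for $k=0$ and cancel for $k=\pi$. So this complement is
$\sM$ for $k=0$ and $\sA\oplus\sD$ for $k=\pi$. Now $\nu$ of a matrix is the sum of
$\nu$ of an invertible diagonal block and $\nu$ of its Schur complement. This gives
\eqref{index}, as well as $\nu(\widehat H-E)=\nu(H^\circ-E)+\nu(\sM)$, and hence
\eqref{index2}.
\end{proof}

The last three terms in \eqref{index2} never involve the potentials on $X$ and on
$Y$ together. Thus, when $\xi$ vanishes, the two faces affect the eigenvalue count
additively. The next lemma turns this into a bound on a Green's function.

\begin{lemma}\label{lem-B}
In the setting of Theorem~\ref{th-power}, let $\eta=q^{-80d}$ and $z_0=E_0+i\eta$.
If $q$ is large and $\int_I\tau_q\le\eta^{33}$, then
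\[
\|\sB(z_0)\|\le Cq^d\eta^4
\]
with probability at least $1-Cq^{2d}\eta$.
\end{lemma}

\begin{proof}
Write $I=(E_0-\rho,E_0+\rho)$. Fix $x\in X$ and $y\in Y$, and let $V_x+\alpha$ and
$V_y+\beta$ be independent copies of $V_x$ and $V_y$. Denote by $\widehat H_{ab}$ the
operator $\widehat H$ with $a$ added at $x$ and $b$ added at $y$, and put
\[
\Xi(E)=\nu(\widehat H_{\alpha\beta}-E)-\nu(\widehat H_{\alpha0}-E)
-\nu(\widehat H_{0\beta}-E)+\nu(\widehat H_{00}-E).
\]
By \eqref{index2}, for almost every $E$, $\Xi(E)$ is the same combination of four
variables, each distributed as $\xi(E)$. Hence $\bbE\int_I|\Xi|\le4\eta^{33}$, and
outside an event of probability $C\eta$,
\begin{equation}\label{goodxy}
\int_I|\Xi|\le\eta^{32},\qquad|\alpha|\ge\eta,\qquad|\beta|\ge\eta .
\end{equation}
Assume \eqref{goodxy}. Since $\Xi$ is the difference of two rank one spectral
shifts, $\int_\bbR|\Xi|\le2|\alpha|\le C$. For nonreal $z$, with
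$\widehat G=(\widehat H-z)^{-1}$, let
\begin{equation}\label{Fdef}
\begin{split}
F(z)&=\frac{\det(\widehat H_{\alpha\beta}-z)\det(\widehat H_{00}-z)}
{\det(\widehat H_{\alpha0}-z)\det(\widehat H_{0\beta}-z)}\\
&=1-\frac{\alpha\beta\,\widehat G(x,y)^2}
{(1+\alpha\widehat G(x,x))(1+\beta\widehat G(y,y))}.
\end{split}
\end{equation}
Integration by parts gives $F=e^{-h_1-h_2}$, where
\[
h_1(z)=\int_I\frac{\Xi(E)}{E-z}\,dE,\qquad
h_2(z)=\int_{\bbR\setminus I}\frac{\Xi(E)}{E-z}\,dE .
\]

The function $\phi=e^{-h_2}-1=Fe^{h_1}-1$ is analytic and bounded by $C$ on the disk
$|z-E_0|\le\rho/2$. Consider the part of its boundary on which $|\Im z|\ge\rho/4$.
This is two thirds of the circle. There $|h_1|\le C\eta^{32}$. Also
$|F-1|\le Ce^{-cq}$ there, by the Combes--Thomas estimate and because
\[
(1+\alpha\widehat G(x,x))^{-1}=1-\alpha(\widehat H_{\alpha0}-z)^{-1}(x,x)
\]
is bounded, as is the corresponding factor at $y$. So $|\phi|\le C\eta^{32}$ on this
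part of the boundary. For large $q$, its harmonic measure at $z_0$ exceeds $1/2$,
and the two constants theorem gives $|\phi(z_0)|\le C\eta^{16}$. As
$|h_1(z_0)|\le\eta^{31}$, we get $|F(z_0)-1|\le C\eta^{16}$.

At $z_0$, each factor in the last denominator of \eqref{Fdef} is at most $C/\eta$ in
modulus, and $|\alpha\beta|\ge\eta^2$. Therefore
$|\widehat G(x,y;z_0)|\le C\eta^6$. Taking a union over $x$ and $y$, we find that
$\|\widehat G_{XY}\|\le Cq^d\eta^6$ with the stated probability.

Finally, $\sM^{-1}$ is the restriction of $\widehat G$ to $X\cup Y$, so
$\sA\widehat G_{XY}+\sB\widehat G_{YY}=0$. The inverse of $\widehat G_{YY}$ is the
Schur complement of $\widehat H-z_0$ on $Y$. Both it and $\sA$ have norm at most
$C/\eta$, so $\|\sB\|\le C\eta^{-2}\|\widehat G_{XY}\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-power}]
Let $\eta$ and $z_0$ be as in Lemma~\ref{lem-B}, which applies since
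$33\cdot80\le3000$. Put the i.i.d.\ potential on the torus $\bbT=(\bbZ/5q\bbZ)^d$.
Each of the $2d$ sets $\{q\le\pm x_j\le2q\}$ is a copy of $\Sigma_q$. With probability
at least $1-Cq^{2d}\eta$, the conclusion of Lemma~\ref{lem-B} holds for all of them.
Assume this, and evaluate all resolvents at $z_0$.

Let $\psi=G_\bbT\delta_0$, fix $j$, and let $\Omega=\{|x_j|>q\}$. By \eqref{gre},
$\psi$ equals $-G_\Omega\varphi$ on $\Omega$, where $\varphi$ is supported on the
layers $|x_j|=q+1$ and $\|\varphi\|\le1/\eta$. Apply \eqref{gre} again, to the subset
$\{q<|x_j|<2q\}$ of $\Omega$, which consists of the interiors of two slabs. It shows
that the block of $G_\Omega$ from $\{|x_j|=q+1\}$ to $\{|x_j|\ge2q\}$ has norm at
most $C\eta^{-1}q^d\eta^4$. Summing over $j$,
\[
\|\Pi_{\{|x|\ge2q\}}\psi\|\le Cq^d\eta^2 .
\]
A third use of \eqref{gre}, for the cube $Q=Q_{2q}\subset\bbT$, gives
$|G_Q(0,u;z_0)|\le Cq^d\eta$ for all $u\in\partial_{2q}$.

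By the Wegner estimate, $\|G_Q(E_0)\|\le\eta^{-1/3}$ outside an event of probability
$Cq^d\eta^{1/3}$. In that case
\[
\|G_Q(E_0)-G_Q(z_0)\|\le\eta\|G_Q(E_0)\|^2\le\eta^{1/3}.
\]
So $|G_Q(0,u;E_0)|\le C\eta^{1/3}$ with probability at least $1-Cq^d\eta^{1/3}$.
Using Cauchy--Schwarz and the a priori bound on the remaining event,
\[
\bbE|G_Q(0,u;E_0)|^{1/8}\le C\eta^{1/24}+C(q^d\eta^{1/3})^{1/2}\le Cq^{-3d}.
\]
For large $q$ this is \eqref{asfh} with $r=2q$ and strict inequality, at $z=E_0$. The
left side of \eqref{asfh} is continuous in $z$ at $E_0$, since the a priori bound
gives uniform integrability. Thus \eqref{asfh} holds for all $z$ near $E_0$, and
$E_0\in\calL$.
\end{proof}

\section{Proof of Theorem \ref{th-main}}

In this section we assume (B), with $|W_x|\le R$ and $|E|\le R$. The letter $\kappa$
stands for constants, not less than $1$, which depend only on $d$, $\lambda$ and $R$
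and may change from line to line. No constant will depend on the size of any set.
We write $\bbE_D$ for the average over $\{\omega_x\}_{x\in D}$ alone.

Let $\Lambda$ be a finite graph of degree at most $2d$, and let $z=E+i\eta$ with
$\eta\ge0$. For $S\subset\Lambda$, let $H^S$ be $H_\Lambda$ with $\lambda\omega_x$
replaced by $-i\lambda$ at every $x\in S$, and let $G^S=(H^S-z)^{-1}$. This inverse
exists almost surely. Indeed, $\det(H^S-z)$ is a polynomial in
$\{\omega_x\}_{x\notin S}$, and its top coefficient is a multiple of the determinant
of the $S\times S$ block, whose imaginary part is negative definite. The
\emph{scattering matrix} is the operator on $\ell^2(S)$ given by
\[
\calS^S=1+2i\lambda\,G^S_{SS}.
\]
From $\Im G^S=(G^S)^*(\lambda\Pi_S+\eta)G^S$ we get
\begin{equation}\label{unit}
1-(\calS^S)^*\calS^S=4\lambda\eta\,\Pi_S(G^S)^*G^S\Pi_S .
\end{equation}
So $\calS^S$ is a symmetric contraction, and it is unitary if $\eta=0$. For disjoint
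$A,B\subset\Lambda$, the conductance between them is
\[
g_\Lambda(A,B)=\|\calS^{A\cup B}_{BA}\|_2^2=g_\Lambda(B,A).
\]
In particular, $g_q(E)=g_{\Sigma_q}(X,Y)$ at $z=E$.

Our first lemma describes the effect of removing leads. In it, and in
Lemma~\ref{lem-var}, the adjacency matrix may be replaced by any real symmetric
matrix.

\begin{lemma}\label{lem-reinsert}
Let $A,B,D$ be disjoint subsets of $S$, and write $\calS=\calS^S$ and
$\calS'=\calS^{S\setminus D}$. Then, for $x,y\in S\setminus D$,
\begin{gather}
\bbE_D\det\calS'_{AA}=\det\calS_{AA},\qquad
|\calS_{xy}|^{1/2}\le\bbE_D|\calS'_{xy}|^{1/2},\label{mean}\\
\bbE_D\|\calS'_{BA}\|_2^2\le\|\calS_{B\cup D,A}\|_2^2,\label{flux}\\
\bbE_D\|\calS'_{BA}-\calS_{BA}\|_2^{1/2}\le
5\,\|\calS_{BD}\|_2^{1/2}\|\calS_{DA}\|_2^{1/2}.\label{weak}
\end{gather}
If $\eta>0$, then also $|G^S(x,y)|^a\le\bbE_D|G^{S\setminus D}(x,y)|^a$ for all
$a>0$ and $x,y\in\Lambda$, and $\bbE_DG^{S\setminus D}=G^S$.
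\end{lemma}

\begin{proof}
Write $\omega_x=-i\frac{1+\zeta_x}{1-\zeta_x}$. The $\zeta_x$ are independent and
uniform on the unit circle. Points of the open unit disk correspond to
$\Im\omega_x<0$, and $\zeta_x=0$ corresponds to a lead. Let
$Z=\mathrm{diag}(\zeta_x)_{x\in D}$. Then $H^{S\setminus D}-H^S=-2i\lambda Z(1-Z)^{-1}$,
and the resolvent identity gives, with $S'=S\setminus D$,
\begin{equation}\label{redheffer}
\calS'=\calS_{S'S'}+\calS_{S'D}\,Z(1-\calS_{DD}Z)^{-1}\calS_{DS'} .
\end{equation}
For $|w|=1$, $wZ$ has the same law as $Z$. So we may fix $Z$, replace it by $wZ$, and
average over $w$ only. The resulting $\calS'(w)$ is a rational function of $w$. It is
analytic for $|w|<1$, where it is a contraction by the computation leading to
\eqref{unit}, and $\calS'(0)=\calS_{S'S'}$. The mean value property and
subharmonicity give \eqref{mean}. If $\eta>0$, the whole resolvent is analytic in $w$
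and bounded by $1/\eta$, and the last assertion follows in the same way.

For $e\in\ell^2(A)$, the Taylor coefficients of $\calS'_{BA}(w)e$ are $\calS_{BA}e$ and
$\calS_{BD}v_n$, $n\ge0$, where $v_n=Z(\calS_{DD}Z)^n\calS_{DA}e$. As $\calS$ is a
contraction,
\[
\|\calS_{BD}v_n\|^2\le\|v_n\|^2-\|v_{n+1}\|^2 .
\]
The sum over $n$ is thus at most $\|\calS_{DA}e\|^2$. Parseval's identity, summed over
a basis of $\ell^2(A)$, gives \eqref{flux}.

For \eqref{weak}, let $\mathcal R(w)=(1-w\calS_{DD}Z)^{-1}$. Then $\mathcal R(0)=1$,
and $\Re\mathcal R(w)\ge0$ for $|w|<1$. By \eqref{redheffer} and homogeneity, it
suffices to show that the mean of $\|a\mathcal Rb\|_2^{1/2}$ over the circle is at most
$5$ whenever $\|a\|_2=\|b\|_2=1$. The matrix $a\mathcal Rb$ is a block of
\[
\Phi(w)=\begin{pmatrix}a\\ b^*\end{pmatrix}\mathcal R(w)
\begin{pmatrix}a^*&b\end{pmatrix},
\]
which satisfies $\Re\Phi\ge0$, $\Phi(0)\ge0$ and $\tr\Phi(0)=2$. For $t>0$ we have
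\[
|\det(1+t\Phi)|^2\ge\det(1+t^2\Phi^*\Phi)\ge1+t^2\|\Phi\|_2^2 .
\]
The logarithm of the left side is harmonic in the disk and is at most $4t$ at $w=0$.
By Fatou's lemma, the mean of $\log(1+t^2\|\Phi\|_2^2)$ over the unit circle is at
most $4t$. Hence $\|\Phi\|_2>1/t$ on a set of normalized measure at most
$4t/\log2\le6t$. The mean of $\|\Phi\|_2^{1/2}$ is therefore at most
$\int_0^\infty\min(1,6u^{-2})\,du<5$.
\end{proof}

Next, we show that what happens inside a lead has only a bounded effect.

\begin{lemma}\label{lem-leads}
Let $A$ and $B$ be disjoint. Let $M$ and $M'$ be invertible matrices whose imaginary
parts are at most $-\frac\lambda2\Pi_A$, and suppose that $K=M-M'$ satisfies
$K=K_{AA}$. Then
\[
\|(M'^{-1})_{AB}\|_2\le\left(1+2\|K\|/\lambda\right)\|(M^{-1})_{AB}\|_2 .
\]
In particular, deleting any set of bonds with both ends in $A$, or with both ends in
$B$, changes $g_\Lambda(A,B)$ by a factor between $\kappa^{-1}$ and $\kappa$.
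\end{lemma}

\begin{proof}
If $M'\psi=\varphi\in\ell^2(A)$, then
$\frac\lambda2\|\Pi_A\psi\|^2\le|\Im\ip\psi\varphi|\le\|\Pi_A\psi\|\|\varphi\|$. So
$\|(M'^{-1})_{AA}\|\le2/\lambda$. Now use
$(M'^{-1})_{AB}=\big(1+(M'^{-1})_{AA}K\big)(M^{-1})_{AB}$. For the last statement,
$\|K\|\le2d$, and we treat $A$ and $B$ in turn.
\end{proof}

After such a deletion, a component which does not meet both $A$ and $B$ contributes
nothing to the conductance and may be discarded.

For $\eta=0$, let $T_n\in[0,1]$ be the squared singular values of
$\calS^{A\cup B}_{BA}$, and define
\[
p_\Lambda(A,B)=\bbE\Big[1-\prod_n(1-T_n)\Big]=p_\Lambda(B,A).
\]
Since $g=g_\Lambda(A,B)=\sum_nT_n$, the bracket lies between $1-e^{-g}$ and
$\min(1,g)$. Thus
\begin{equation}\label{pg}
\tfrac12\,\bbE\min(1,g_\Lambda(A,B))\le p_\Lambda(A,B)\le\bbE\min(1,g_\Lambda(A,B)).
\end{equation}

\begin{lemma}\label{lem-var}
Let $\eta=0$ and $U_A=\det\calS^A$. Then
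\begin{equation}\label{var}
p_\Lambda(A,B)=\bbE|U_A-\bbE_BU_A|^2 .
\end{equation}
Consequently, $p_\Lambda$ is increasing and subadditive in each of its two arguments.
\end{lemma}

\begin{proof}
By unitarity, $|U_A|=1$ and $|\det\calS^{A\cup B}_{AA}|^2=\prod_n(1-T_n)$. By
\eqref{mean}, $\bbE_BU_A=\det\calS^{A\cup B}_{AA}$. This proves \eqref{var}. The
operators $\bbE_B$ are commuting orthogonal projections in $L^2(\bbP)$, and
$\bbE_{B\cup B'}=\bbE_B\bbE_{B'}$. Hence
\[
1-\bbE_B\le1-\bbE_{B\cup B'}\le(1-\bbE_B)+(1-\bbE_{B'}),
\]
the second bound being the Efron--Stein inequality \cite{ES}. This proves the claim
for the second argument, and symmetry gives it for the first.
\end{proof}

The same determinant links the conductance to the eigenvalues.

\begin{lemma}\label{lem-thouless}
For all $q\ge2$, $\bbE\min(1,g_q(E))\le\kappa\,\tau_q(E)$.
\end{lemma}

\begin{proof}
Let $\widehat g$, $\widehat p$ and $\widehat U_X$ be the quantities defined above, for
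the operator $\widehat H$ at $z=E$ and the sets $X$ and $Y$. Write
$\sA=\sA_0+\lambda\omega_X$, where $\omega_X=\mathrm{diag}(\omega_x)_{x\in X}$, and let
$\sK=\sA_0-\sB\sD^{-1}\sB^t$. Neither $\sA_0$ nor $\sK$ depends on $\omega_X$, and
$\sA_0$ does not depend on $\omega_Y$. By \eqref{index} and a further Schur
complement,
\begin{equation}\label{xiK}
\xi(E)=\nu(\sK+\lambda\omega_X)-\nu(\sA_0+\lambda\omega_X).
\end{equation}

Let $K$ be a real symmetric matrix on $\ell^2(X)$ with eigenvalues $k_n$. For
$\Im z>0$, the mean value property gives Lloyd's formula,
$\bbE_X(K+\lambda\omega_X-z)^{-1}=(K-i\lambda-z)^{-1}$. So the averaged eigenvalue
counting measure of $K+\lambda\omega_X$ is a sum of Cauchy laws of width $\lambda$
centered at the $k_n$. Therefore
$\bbE_X\nu(K+\lambda\omega_X)=\frac1\pi\sum_n\arg(k_n+i\lambda)$, and
\[
\exp\big(2\pi i\,\bbE_X\nu(K+\lambda\omega_X)\big)
=\det\frac{K+i\lambda}{K-i\lambda}.
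\]
With leads on $X$ only, the $X\times X$ block of the resolvent is
$(\sK-i\lambda)^{-1}$. So for $K=\sK$ the right side equals $\widehat U_X$. For
$K=\sA_0$ it is a variable $U_0$ which does not depend on $\omega_Y$. By \eqref{xiK},
$\widehat U_X=U_0\exp(2\pi i\,\bbE_X\xi)$. Since $\bbE_Y$ is an orthogonal projection
which fixes $U_0$, \eqref{var} gives
\[
\widehat p\le\bbE|\widehat U_X-U_0|^2=\bbE\big[4\sin^2(\pi\,\bbE_X\xi)\big]
\le4\pi\,\bbE|\xi|=4\pi\tau_q(E).
\]

It remains to compare $\widehat g$ with $g_q$. Let $J$ be the diagonal matrix equal to
$\sqrt2$ on $X\cup Y$ and to $1$ elsewhere. Then $\widehat H^{X\cup Y}-E=JMJ$, where $M$
is obtained from $H_{\Sigma_q}^{X\cup Y}-E$ by halving its $X\times X$ and $Y\times Y$
blocks. These blocks have norm at most $2d+2R+\lambda$. Two applications of
Lemma~\ref{lem-leads} give $g_q\le\kappa\widehat g$, and \eqref{pg} completes the
proof.
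\end{proof}

We turn to barriers in series. For $\eta\ge0$, set
\[
\vartheta_\Lambda(A,B)=\bbE\min\big(1,g_\Lambda(A,B)\big)^{1/4}.
\]

\begin{lemma}\label{lem-series}
Let $\Lambda$ be the disjoint union of $\Lambda_1$ and $\Lambda_2$. Let $A,D_1$ be
disjoint subsets of $\Lambda_1$, and $B,D_2$ disjoint subsets of $\Lambda_2$. If every
bond between $\Lambda_1$ and $\Lambda_2$ joins $D_1$ to $D_2$, then
\[
\vartheta_\Lambda(A,B)\le\kappa\,\vartheta_{\Lambda_1}(A,D_1)\,
\vartheta_{\Lambda_2}(D_2,B).
\]
\end{lemma}

\begin{proof}
Let $a^2=g_{\Lambda_1}(A,D_1)$ and $b^2=g_{\Lambda_2}(D_2,B)$. These variables are
independent. Put $D=D_1\cup D_2$, $S=A\cup B\cup D$ and $\calS=\calS^S$. Let $\Gamma$ be
the adjacency matrix of the bonds between $\Lambda_1$ and $\Lambda_2$, and let
$\widetilde G$ be $G^S$ with these bonds deleted. Then
\[
G^S=\widetilde G-G^S\Gamma\widetilde G,\qquad\Gamma=\Gamma_{DD},\qquad
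\widetilde G_{BA}=0,\qquad 2\lambda\|\widetilde G_{DA}\|_2=a .
\]
Since $\|G^S_{SS}\|\le1/\lambda$, it follows that
$\|\calS_{B\cup D,A}\|_2\le\kappa a$, and in the same way
$\|\calS_{A\cup D,B}\|_2\le\kappa b$. Furthermore,
$\calS_{BA}=-\calS_{BD}\Gamma\widetilde G_{DA}$, so $\|\calS_{BA}\|_2\le\kappa ab$.

Now remove the leads from $D$. By \eqref{weak},
$\bbE_D\,g_\Lambda(A,B)^{1/4}\le\kappa(ab)^{1/2}$. By \eqref{flux} and Jensen's
inequality, the same average is at most $\kappa a^{1/2}$, and by symmetry it is at most
$\kappa b^{1/2}$. As $\min(1,a,b,ab)=\min(1,a)\min(1,b)$,
\[
\bbE_D\min\big(1,g_\Lambda(A,B)\big)^{1/4}\le\kappa\min(1,a)^{1/2}\min(1,b)^{1/2}.
\]
Take expectations and use independence.
\end{proof}

We apply these lemmas to shells. For integers $0\le a<b$, let $g_{a,b}$ be the
conductance between $\partial_a$ and $\partial_b$ in the graph
$\{x\in\bbZ^d\mid a\le|x|\le b\}$. At $z=E$, let
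\[
m(a,b)=\bbE\min(1,g_{a,b}),\qquad\vartheta(a,b)=\bbE\min(1,g_{a,b})^{1/4},
\qquad u(q)=m(q,2q).
\]
Note that $m\le\vartheta\le m^{1/4}$.

\begin{lemma}\label{lem-shell}
For all $q\ge2$,
\begin{gather}
u(q)\le\kappa\,\bbE\min(1,g_q(E)),\label{start}\\
m(a,b)\le\kappa\,(1+a/q)^d\,u(q)\qquad\text{if }b\ge a+2q,\label{parallel}\\
u(24q)\le\kappa\,u(q)^2.\label{rg}
\end{gather}
\end{lemma}

\begin{proof}
Let $\bbT$ be a torus of side greater than $2b+1$. Deleting bonds inside $Q_a$ and
inside $\{|x|\ge b\}$ isolates the shell. So, by Lemma~\ref{lem-leads} and \eqref{pg},
\begin{equation}\label{embed}
\kappa^{-1}m(a,b)\le p_\bbT(Q_a,\{|x|\ge b\})\le\kappa\,m(a,b).
\end{equation}

To prove \eqref{start}, take the side of $\bbT$ to be $5q$. By Lemma~\ref{lem-var},
\[
p_\bbT(Q_q,\{|x|\ge2q\})\le\sum_{j=1}^d p_\bbT(\{|x_j|\le q\},\{|x_j|\ge2q\}).
\]
In the $j$th term, deleting bonds inside the two leads isolates two copies of
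$\Sigma_q$, whose conductances add. Hence each term is at most
$\kappa\,\bbE\min(1,g_q(E))$.

To prove \eqref{parallel}, take $\bbT$ large. Cover $Q_a$ by at most $(1+a/q)^d$ cubes
$v+Q_q$ with $v\in Q_a$. For each such $v$, $\{|x|\ge b\}\subset\{|x-v|\ge2q\}$. By
Lemma~\ref{lem-var} and translation invariance,
\[
p_\bbT(Q_a,\{|x|\ge b\})\le(1+a/q)^d\,p_\bbT(Q_q,\{|x|\ge2q\}),
\]
and \eqref{embed} applies to both sides.

To prove \eqref{rg}, let $a_i=24q+3qi$ for $0\le i\le7$. Let $b_i=a_{i+1}-1$ for $i<7$,
and $b_7=48q$. Then $b_i\ge a_i+2q$. Use Lemma~\ref{lem-series} seven times, with
$D_1=\partial_{b_i}$ and $D_2=\partial_{a_{i+1}}$, and then \eqref{parallel}:
\[
u(24q)\le\vartheta(24q,48q)\le\kappa\prod_{i=0}^7\vartheta(a_i,b_i)
\le\kappa\prod_{i=0}^7m(a_i,b_i)^{1/4}\le\kappa\,u(q)^2 .\qedhere
\]
\end{proof}

Let $\kappa_1$ be the constant in \eqref{rg}, and set $u_c=1/(e\kappa_1)$.

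\begin{proposition}\label{prop-rg}
If $u(q)\le u_c$ for some $q\ge2$, then $E\in\calL$, and \eqref{fm} holds with $s=1/2$
and $\gamma^{-1}\le\kappa q(\log q)^5$.
\end{proposition}

\begin{proof}
Iterating \eqref{rg} gives $u(24^nq)\le\exp(-2^n)$. With $b=2\cdot24^nq$,
\eqref{parallel} yields
\begin{equation}\label{point}
\vartheta(0,b)\le\kappa\exp(-2^n/4).
\end{equation}
This decays faster than any power of $b$, so from now on we can afford volume factors.
We use an iteration of Simon--Lieb type, as in \cite{ASFH}.

Let $\Im z>0$, and write $\vartheta(0,b;z)$ for $\vartheta(0,b)$ evaluated at $z$. Let
$\bbT$ be a large torus, and for $y\ne0$ put
\[
f(y)=\vartheta_\bbT(\{0\},\{y\})=\bbE|\calS^{\{0,y\}}_{0y}|^{1/2}\le1 .
\]
Let $|y|>b+1$. By Lemma~\ref{lem-series} with $\Lambda_1=Q_b$, followed by
Lemma~\ref{lem-leads},
\[
f(y)\le\kappa\,\vartheta(0,b;z)\,\vartheta_{\bbT\setminus Q_b}(\partial_{b+1},\{y\})
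\le\kappa\,\vartheta(0,b;z)\,\vartheta_\bbT(Q_{b+1},\{y\}).
\]
With $S=Q_{b+1}\cup\{y\}$, the last factor is at most
$\sum_{v\in Q_{b+1}}\bbE|\calS^S_{vy}|^{1/2}$. By \eqref{mean}, with
$D=Q_{b+1}\setminus\{v\}$, the term indexed by $v$ is at most $f(y-v)$. Therefore
\begin{equation}\label{SL}
f(y)\le\kappa_2\,(2b+3)^d\,\vartheta(0,b;z)\max_{|v|\le b+1}f(y-v),
\end{equation}
where $\kappa_2$ depends only on $d$, $\lambda$ and $R$.

By \eqref{point}, there is an $n$ with $2^n\le\kappa\log q$ for which
$\kappa_2(2b+3)^d\vartheta(0,b)\le1/4$. Since $24<2^5$, we have
$b\le\kappa q(\log q)^5$. By bounded convergence, $\vartheta(0,b;z)\to\vartheta(0,b)$ as
$z\to E$. So for $z$ near $E$, the coefficient in \eqref{SL} is at most $1/2$, and
iteration gives
\[
f(y)\le2\cdot2^{-|y|/(b+1)} .
\]

It remains to remove the two leads. For $x\in S$, the rank one formula reads
\[
G^{S\setminus\{x\}}(x,y)=\frac{1-\zeta_x}{1-\calS^S_{xx}\zeta_x}\,G^S(x,y).
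\]
The mean of $|1-a\zeta|^{-1/2}$ over the unit circle is bounded uniformly in $|a|\le1$.
Applying this at $0$ and at $y$, we get $\bbE|G_\bbT(0,y;z)|^{1/2}\le\kappa f(y)$. At
fixed nonreal $z$, $G_\bbT(0,y;z)$ converges boundedly to $G(0,y;z)$ as the side of
$\bbT$ tends to infinity, by \eqref{gre} and the Combes--Thomas estimate. Together with
the a priori bound for $y=0$, this proves \eqref{fm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
By \eqref{start} and Lemma~\ref{lem-thouless},
\begin{equation}\label{chain}
u(q)\le\kappa_3\,\bbE\min(1,g_q(E))\le\kappa_4\,\tau_q(E),
\end{equation}
with $\kappa_3$ and $\kappa_4$ depending only on $d$, $\lambda$ and $R$. Take
$\tau_c=u_c/\kappa_4$ and apply Proposition~\ref{prop-rg}.
\end{proof}

\section{Proof of Corollaries \ref{cor-char}, \ref{cor-dich}, \ref{cor-dyn} and
Proposition \ref{prop-converse}}

We begin with the proposition, on which two of the corollaries depend.

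\begin{proof}[Proof of Proposition \ref{prop-converse}]
Since $|\xi|\le2|X|$ by \eqref{index}, we may assume $q\ge8$. Let $|E-E_0|<\delta/2$,
where $\delta$ is as in the definition of $\calL$, and let $z=E+i\eta$ with $\eta>0$
small. Let $x$ and $y$ lie in the layers $1$ and $q-1$ of the slab.

Expand $G^\circ(x,y)$ by \eqref{gre} with $\Omega=\{1\le x_1<\lfloor q/2\rfloor\}$. This
produces factors $G^\circ(v',y)$, with $v'$ in the layer $\lfloor q/2\rfloor$. Expand
each of these by \eqref{gre} in the cube $Q$ of radius $\lfloor q/4\rfloor$ around $v'$.
This produces factors $G_Q(v',w)$, with $w$ on the boundary of $Q$. Finally, regard $Q$
as a subset of $\bbZ^d$, with independent potentials outside it, and use \eqref{gre}
once more to express $G_Q(v',w)$ through $G$.

The outcome is a sum of at most $Cq^{3d}$ products. Each has at most four factors, and
one of them is an entry of $G$ across a distance of at least $\lfloor q/4\rfloor$.
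H\"older's inequality, \eqref{fm} and the a priori bound give
\[
\bbE|G^\circ(x,y;z)|^{s/4}\le Ce^{-cq}.
\]
By Fatou's lemma this also holds at $z=E$. So, for some $c'>0$,
$\|\sB\|\le e^{-c'q}$ with probability at least $1-Ce^{-c'q}$.

Apply the Wegner estimate to the potentials on $X$ and on $Y$, with the interior fixed.
It shows that $\|\sA^{-1}\|<e^{c'q}$ and $\|\sD^{-1}\|<e^{c'q}$ with probability at least
$1-Cq^de^{-c'q}$. When all three bounds hold, $\sM$ stays invertible as $\sB$ is replaced
by $t\sB$, $0\le t\le1$. Then $\nu(\sM)=\nu(\sA)+\nu(\sD)$, and $\xi(E)=0$. Since
$|\xi|\le2|X|$ in any case, the proposition follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-char}]
Combine Theorem~\ref{th-power} with Proposition~\ref{prop-converse}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-dich}]
If $E\in\calL$, use Proposition~\ref{prop-converse} and Lemma~\ref{lem-thouless}. If
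$E\notin\calL$, then $u(q)>u_c$ for all $q\ge2$ by Proposition~\ref{prop-rg}, and
\eqref{chain} gives the second alternative with $g_c=u_c/\kappa_3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-dyn}]
We have $J\subset\calL$. Under (A), the first bound is a known consequence of \eqref{fm};
see \cite{A} and \cite[Appendix A]{ASFH}. Under (B) the potential is unbounded, so we
give the argument, which follows \cite{G,St}.

Let $z=E+i\eta$ with $\eta>0$, and let $\varphi(y)=G(x,y)/G(x,x)$. This ratio does not
depend on $\omega_x$, and $\varphi(x)=1$. Since $\Im G(x,x)=\eta\sum_y|G(x,y)|^2$,
\[
\eta|G(x,y)|^2=\frac{|\varphi(y)|^2}{\|\varphi\|^2}\,\Im G(x,x)
\le|\varphi(y)|^s\,\Im G(x,x).
\]
The last assertion of Lemma~\ref{lem-reinsert} holds on $\bbZ^d$ for finite $S$, with the
same proof. As $|G^{\{x\}}(x,x)|\le1/\lambda$, it gives
\[
\bbE_{\{x\}}\Im G(x,x)\le|G^{\{x\}}(x,x)|\le\lambda^{s-1}\,\bbE_{\{x\}}|G(x,x)|^s .
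\]
Hence $\eta\,\bbE|G(x,y)|^2\le\lambda^{s-1}\bbE|G(x,y)|^s$. By compactness,
$\eta\,\bbE|G(x,y)|^2\le Ce^{-\gamma|x-y|}$ for all small $\eta$ and all $E$ in a bounded
open interval $J'\supset J$.

The complex spectral measure of the pair $\delta_x,\delta_0$ is the weak limit of
$\frac\eta\pi\ip{\delta_x}{(H-z)^{-1}(H-\bar z)^{-1}\delta_0}dE$. So its total variation
on $J'$ is at most
\[
\liminf_{\eta\to0}\frac\eta\pi\int_{J'}\sum_y|G(x,y;z)|\,|G(0,y;z)|\,dE .
\]
By Fatou's lemma and Cauchy--Schwarz, the expectation of this is at most
$C\sum_ye^{-\gamma(|x-y|+|y|)/2}\le Ce^{-\gamma|x|/4}$. This proves the first bound.

In both cases, the second bound follows by summing the first over $|x|>r$. The last
statement follows from the RAGE theorem and translation invariance.
\end{proof}

\section{An Analysis of the Energies Outside the Localization Set}

In this last section we use the constant threshold in the opposite direction. The
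eigenvalue spacing of a sample of size $q$ is of order $q^{-d}$. The picture of
\cite{T} thus suggests that a sample which is not insulating is crossed in a time of
order $q^d$ at most. To state this in the terms of \cite{BLS}, let
$\overline P(r,T)=\bbE P_{\delta_0}(r,T)$ and
\[
\overline\alpha_u^-=\sup\left\{\alpha>0\ \Big|\
\liminf_{T\to\infty}\frac{\log\overline P(T^\alpha,T)}{\log T}>-\infty\right\}.
\]
Germinet and Klein \cite{GK2} proved, for a broad class of random Schr\"odinger operators,
that the transport exponent outside the region of localization is at least $1/(2d)$. For
class (B) we obtain $1/d$. We also show that the length at which the Thouless number
becomes small diverges, at the boundary of $\calL$, with an exponent of at least $2/d$.
The argument for the latter is that of Chayes, Chayes, Fisher and Spencer \cite{CCFS},
applied to the shell conductance.

\begin{theorem}\label{th-deloc}
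Assume {\rm(B)}, and let $E\notin\calL$. There is a $c>0$ such that, for all $q\ge2$:
\begin{enumerate}
\item $\overline P(q,T)\ge c\,T^{-2}q^{-d}$ whenever $T\ge q^d/c$. In particular,
$\overline\alpha_u^-\ge1/d$.
\item $\tau_q(E')\ge c$ whenever $|E'-E|\le c\,q^{-d/2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $R\ge|E|+1$ with $|W_x|\le R$. By Proposition~\ref{prop-rg}, $u(r)>u_c$ at the
energy $E$, for all $r\ge2$.

1. Let $r=q+1$ and $\eta=1/T\le1$, and let $z=E'+i\eta$ with $|E'-E|\le\eta$. Consider the
shell $\Lambda=\{r\le|x|\le2r\}$ with $S=\partial_r\cup\partial_{2r}$. By the resolvent
identity,
\[
\|\calS^S(E)-\calS^S(z)\|_2^2\le
8\lambda^2\eta^2\,\|\Pi_SG^S(E)\|_2^2\,\|G^S(z)\Pi_S\|^2 .
\]
The last factor is at most $1/(4\lambda\eta)$, by \eqref{unit}. Also
$\lambda\|\Pi_SG^S(E)\|_2^2=\tr\Im G^S(E)$. For $x\notin S$, $\Im G^S(x,x;E)$ is the
boundary value of a nonnegative harmonic function of $\zeta_x$, whose value at $0$ is at
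most $1/\lambda$. For $x\in S$ it is itself at most $1/\lambda$. So
$\bbE\tr\Im G^S(E)\le|\Lambda|/\lambda$, and
\[
\bbE\|\calS^S(E)-\calS^S(z)\|_2^2\le2\eta|\Lambda|/\lambda .
\]
It follows that $u_c\le2\,\bbE g_{r,2r}(z)+4\eta|\Lambda|/\lambda$. If $T\ge q^d/c$ with $c$
small, then $\bbE g_{r,2r}(z)\ge u_c/4$.

Embed the shell in a large torus $\bbT$. By Lemma~\ref{lem-leads} and the last assertion of
Lemma~\ref{lem-reinsert},
\[
\frac{u_c}4\le\kappa\,\bbE g_\bbT(Q_r,\{|x|\ge2r\})
\le\kappa\,(2r+1)^d\sum_{|y|>q}\bbE|G_\bbT(0,y;z)|^2 .
\]
We may pass to the limit $\bbT\to\bbZ^d$, because
$\sum_y|G_\bbT(0,y;z)|^2=\eta^{-1}\Im G_\bbT(0,0;z)$. Finally, by Parseval's identity,
\[
\overline P(q,T)=\frac1{\pi T}\int_\bbR\sum_{|y|>q}\bbE|G(0,y;E'+i/T)|^2\,dE'.
\]
Restricting the integral to $|E'-E|\le1/T$ gives the claim.

2. Let $|E'-E|\le1$ and $t=(E'-E)/\lambda$. In the shell $\{q\le|x|\le2q\}$, replace $E$ by
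$E'$, and replace $\omega_x$ by $\omega_x+t$ at every site without a lead. This changes
$H^S-E$ only on the leads, so by Lemma~\ref{lem-leads} it changes $g_{q,2q}$ by a bounded
factor. The square root of the Cauchy density has its derivative in $L^2$. So the squared
Hellinger distance between the Cauchy law and its translate by $t$ is $O(t^2)$, and the
total variation distance between their $n$-fold products is $O(|t|\sqrt n)$. Therefore, at
the energy $E'$,
\[
u(q)\ge\kappa^{-1}u_c-\kappa\,|E'-E|\,q^{d/2},
\]
and \eqref{chain} completes the proof.
\end{proof}

\end{document}
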